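\documentclass[11pt]{amsart}
\usepackage[margin=0.95in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\WW}{\mathcal{W}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Order and chaos for the autonomous nonlocal pendulum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify all bounded solutions on the line of the fractional Allen--Cahn and Peierls--Nabarro equations when the order $s$ is close to $1$: they are constant, monotone or periodic. This answers a question of Sol\`a-Morales for these equations in that range. The same holds for every potential of pendulum type, above a threshold which depends on the potential.

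We also show that a threshold is unavoidable. For every $s\in(0,1)$, the potentials of pendulum type which generate symbolic dynamics, without any forcing, contain a $C^1$-open and dense set. The cause is that fractional ground states need not be unique, even in dimension one.
\end{abstract}

\maketitle

\section{Introduction}

The aim of this paper is to understand whether nonlocality alone can make a pendulum chaotic. Given $s\in(0,1)$ and a smooth function $W:\R\to\R$, we study the bounded solutions $u:\R\to\R$ of
\begin{equation}\label{EQ}
(-\Delta)^s u+W'(u)=0\qquad\text{in }\R,
\end{equation}
where $(-\Delta)^s$ has symbol $|\xi|^{2s}$. Our structural assumptions are
\begin{equation}\label{W}
\begin{split}
&W(0)=W(1)=W'(0)=W'(1)=0,\qquad W''(0)=W''(1)>0,\\
&W'\text{ has exactly one zero $u_*$ in $(0,1)$, and }W''(u_*)<0.
\end{split}
\end{equation}
We denote by $\WW$ the set of smooth $1$-periodic functions satisfying \eqref{W}, and call them potentials of pendulum type.

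Dipierro, Patrizi and Valdinoci \cite{DPV17} constructed multibump orbits, for $s>1/2$, when the potential is multiplied by a slowly oscillating function $a(x)$; see also \cite{DPV19}. Their orbits are created by the modulation $a$, and they are present for $s=1$ as well. Without modulation, the scalar equation with $s=1$ is integrable: a bounded solution of $-u''=f(u)$ is monotone, or periodic, or consists of a single symmetric bump.

Sol\`a-Morales asked whether this classification remains true for $(-\Delta)^su=f(u)$. Cabr\'e, Csat\'o and Mas \cite[Section 1.1]{CCM} record the conjecture as wide open, and ask in addition whether every periodic solution is even and monotone on half a period. The only cases they list as known are two integrable equations with $s=1/2$, whose solutions are explicit: $f(u)=u^2-u$, by Amick and Toland \cite{AT}, and $f(u)=\sin u$, by Toland \cite{T}.

Our first result answers both questions affirmatively for $s$ close to $1$. No symmetry, minimality or behavior at infinity is assumed.

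\begin{theorem}\label{ORDER}
Let $W$ satisfy \eqref{W}. There exists $s_0=s_0(W)<1$ such that, for $s\in(s_0,1)$, every nonconstant solution $u:\R\to[0,1]$ of \eqref{EQ} is of one of the following types:
\begin{itemize}
\item[(i)] $u$ is strictly monotone, with limits $0$ and $1$;
\item[(ii)] $u$ is periodic and, after a translation, it is even and strictly decreasing on half a period.
\end{itemize}
Two solutions of type {\rm(ii)} with the same value of the first integral \eqref{HAM} are translates of each other.
\end{theorem}

The restriction to values in $[0,1]$ is harmless for periodic potentials, because wells can never be crossed.

\begin{theorem}\label{WELL}
Let $s\in(0,1)$ and let $W\ge0$ be smooth. Every bounded nonconstant solution of \eqref{EQ} satisfies $W(u(x))>0$ for all $x\in\R$.
\end{theorem}

\begin{corollary}\label{ACPN}
If $s<1$ is close enough to $1$, every bounded solution of
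$$(-\Delta)^su=u-u^3\qquad\text{or of}\qquad(-\Delta)^su=\sin u$$
in $\R$ is constant, strictly monotone, or of type {\rm(ii)}. The same is true for \eqref{EQ} with $W\in\WW$ and $s\in(s_0(W),1)$.
\end{corollary}

One may suspect that the threshold $s_0(W)$ is an artifact of the proof. It is not: at any given order $s$, the classification fails for many potentials in $\WW$.

\begin{theorem}\label{CHAOS}
Let $s\in(0,1)$. There is a subset of $\WW$, open and dense for the $C^1$ norm, whose elements $W$ have the following property. There exist $\lambda\in(0,1)$, disjoint compact intervals $J_0,J_1\subset(\lambda,1)$ and $R,\Lambda>0$ such that, for every $e\in\{0,1\}^\Z$, one can find a solution $u:\R\to(0,1)$ of \eqref{EQ} and points $(x_i)_{i\in\Z}$ with
\begin{align*}
&x_0=0,\qquad 10R\le x_{i+1}-x_i\le\Lambda\quad\text{for all }i,\\
&\max_{[x_i-R,\,x_i+R]}u\in J_{e_i}\quad\text{for all }i,\\
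&u\le\lambda\quad\text{outside }\textstyle\bigcup_i[x_i-R,x_i+R].
\end{align*}
If $e$ is periodic, then $u$ can be taken periodic.
\end{theorem}

\begin{corollary}\label{ENTROPY}
For such $W$, equation \eqref{EQ} has bounded solutions which are not periodic and have no limit at either end, and periodic solutions which are not even about any point. The translation flow on its solutions with values in $[0,1]$ has positive topological entropy.
\end{corollary}

The two symbols in Theorem~\ref{CHAOS} correspond to two different ground states of one equation. For $s=1$, conservation of energy forbids this. For $s<1$ it can happen arbitrarily close to a pure power.

\begin{theorem}\label{TWO}
Let $s\in(0,1)$ and $p>1$, with $p<\frac{1+2s}{1-2s}$ if $s<\frac12$, and let $\kappa_0>0$. There is a smooth function $h\ge0$, vanishing on $(-\infty,\nu]$ for some $\nu>0$, with $|h(t)-t_+^p|\le\kappa_0$ for all $t$, such that
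\begin{equation}\label{EQh}
(-\Delta)^su+u=h(u)\qquad\text{in }\R
\end{equation}
has two positive even solutions which vanish at infinity and have different maxima. Both are nondegenerate in the sense of Definition~\ref{PULSE}. Moreover $h(t)-t$ has exactly one positive zero, which is simple.
\end{theorem}

Let us compare these statements with earlier work. Monotone solutions are well understood, see \cite{CSM,CS1,CS2,PSV}. Homoclinic and finite multibump connections between wells were excluded in the autonomous case in \cite{CDP}. Theorem~\ref{WELL} needs no limits at infinity. Its proof uses the Modica-type function introduced for layers in \cite{CSM,CS1} and applied to periodic solutions in \cite{DG}.

For the boundary Yamabe equation, which leads to a different operator of order one, a classification in the spirit of Theorem~\ref{ORDER} was recently obtained in \cite{JLX}. Closeness to $s=1$ was used to prove uniqueness of ground states in \cite{FV}. Here, however, the perturbation is singular: long plateaus are governed by the algebraic tail of the kernel, however small $1-s$ is.

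Uniqueness and nondegeneracy of ground states for pure powers are due to Frank and Lenzmann \cite{FL}, and our proof of Theorem~\ref{TWO} starts from their result. The extension to other nonlinearities is raised as an open problem in \cite{FLS}; see \cite{JZZ} for recent positive results. Theorem~\ref{TWO} shows that no general extension is possible. For the Laplacian, examples of nonuniqueness require higher dimension, see \cite{DPG}.

We stress that our threshold $s_0(W)$ is not explicit. We do not know whether the two model equations in Corollary~\ref{ACPN} obey the classification for all $s\in(0,1)$.

The paper is arranged as follows. Section~\ref{S:HEUR} explains the ideas, and Section~\ref{S:TOOL} gathers auxiliary facts. Theorem~\ref{WELL} is proved in Section~\ref{S:WELL}, Theorem~\ref{ORDER} in Sections~\ref{S:FAR} and~\ref{S:NEAR}, and Theorem~\ref{TWO} in Section~\ref{S:TWO}. Sections~\ref{S:CHAIN} and~\ref{S:CHAOS} contain the construction of chaotic orbits. Two technical proofs are placed in the appendices.

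\section{Some comments on the proofs and on the role of the first integral}\label{S:HEUR}

Equation \eqref{EQ} has a first integral $\HH$. One can think of it as a tension, that is, the total force which the part of $u$ to the left of a point exerts on the part to the right.

To prove Theorem~\ref{ORDER} we show that $\HH$ determines the solution. Comparing $u$ with its reflections then gives symmetry and periodicity. Two solutions may slowly drift out of phase, so we compare them after a change of variable $\phi$ which restores the phase, and we estimate $\phi'-1$. Far from the separatrix of the classical pendulum, this gives a contraction. Near the separatrix, $u$ is a chain of distant layers, which interact through an exponential force, as in \cite{CP}, and an algebraic one, as in \cite{GM}. Either force may dominate. We prove that the tension across a gap depends more strongly on the length of that gap than on all the other lengths together.

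To prove Theorem~\ref{CHAOS} we place copies of two ground states along the line in the prescribed order. They attract one another, and the gaps can be adjusted so that the tension is the same across all of them. We turn this configuration into a solution by a reduction of Lyapunov--Schmidt type; for finitely many fractional bumps, compare \cite{DPW}. Equality of the tensions forces all the Lagrange multipliers to vanish.

\section{Toolbox}\label{S:TOOL}

We write $\sigma:=1+2s$. The letters $c,C$ denote positive constants, and $A\asymp B$ means $cB\le A\le CB$. By Kato's formula \cite{K}, the kernel of $((-\Delta)^s+1)^{-1}$ is
\begin{equation}\label{G}
G(x)=\frac{\sin\pi s}{\pi}\int_0^\infty\frac{t^{2s}\,e^{-t|x|}}{1+2t^{2s}\cos\pi s+t^{4s}}\,dt.
\end{equation}
Thus $G$ is positive and even, has integral $1$, and is smooth and strictly decreasing on $(0,\infty)$. As $x\to+\infty$,
\begin{equation}\label{TAIL}
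G(x)\sim g\,x^{-\sigma},\qquad -G'(x)\sim\sigma g\,x^{-\sigma-1},\qquad g:=\frac{\Gamma(\sigma)\sin\pi s}{\pi}.
\end{equation}
Near the origin, $G\asymp|x|^{2s-1}$ if $s<\frac12$ and $G\asymp\log\frac1{|x|}$ if $s=\frac12$, while $G$ is continuous if $s>\frac12$.

For bounded $u$, equation \eqref{EQh} is equivalent to $u=G*h(u)$. We use the usual bootstrap based on \cite[Propositions 2.8 and 2.9]{Si}. If $h\in C^1$, bounded solutions have a bounded continuous derivative, and they are smooth wherever $h$ is smooth near $u(x)$. If $h$ is smooth, all their derivatives are bounded. The same holds if a smooth source with bounded derivatives is added.

The next lemma compares $G$ with the classical kernel $G_1(x):=\frac12e^{-|x|}$. It is proved in Appendix~\ref{A:D}.

\begin{lemma}\label{D}
Let $s\in[\frac9{10},1)$, $\e:=1-s$ and $D:=G-G_1$. For $j=0,1,2$, with $C$ independent of $s$,
$$x^j|D^{(j)}(x)|\le C\e(1+x)^{-\sigma}\quad(x>0),\qquad x^j\big|(D-gx^{-\sigma})^{(j)}\big|\le C\e x^{-4}\quad(x\ge1).$$
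\end{lemma}

In particular, if $\phi$ is Lipschitz with $\phi'\asymp1$ and $|\phi'-1|\le\theta$, the mean value theorem gives
\begin{equation}\label{BEND}
\begin{split}
|D(\phi(x)-\phi(y))\,\phi'(y)-D(x-y)|&\le C\e\theta\,(1+|x-y|)^{-\sigma},\\
|D'(\phi(y)-\phi(x))\,\phi'(x)\phi'(y)-D'(y-x)|&\le C\e\theta\,|x-y|^{-1}(1+|x-y|)^{-\sigma}.
\end{split}
\end{equation}

\begin{lemma}\label{DECAY}
Let $w>0$ satisfy $G*w\le C_0w$ with $C_0\ge1$. If $v$ is bounded and $|v|\le\frac1{2C_0}G*|v|+Aw$, then $|v|\le2Aw$.
\end{lemma}

\begin{proof}
Iterating $n$ times, $|v|\le(2C_0)^{-n}\|v\|_\infty+Aw\sum_{j<n}2^{-j}$.
\end{proof}

For a kernel $K$ and a bounded function $\rho$ we set
$$T_K[\rho](z):=-\iint_{x<z<y}K'(y-x)\,\rho(x)\,\rho(y)\,dx\,dy.$$
For $K=G$ this converges absolutely, since $\int_0^\infty t|G'(t)|\,dt=\frac12$.

\begin{lemma}\label{FLUX}
Let $\rho$ and $\rho'$ be bounded and continuous, $u:=G*\rho$ and $q\in\R$. Then
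$$T_G[\rho]'=\rho\,u'\qquad\text{and}\qquad T_G[\rho-q]=T_G[\rho]-qu+\tfrac12q^2.$$
Moreover $T_{G_1}[\rho-q]=\frac12\big((v-q)^2-v'^2\big)$, where $v:=G_1*\rho$.
\end{lemma}

\begin{proof}
Write $T_G[\rho](z)=-\int_0^\infty G'(t)\int_{z-t}^z\rho(x)\rho(x+t)\,dx\,dt$. Its derivative is
$$-\rho(z)\int_0^\infty G'(t)\big(\rho(z+t)-\rho(z-t)\big)\,dt=\rho(z)\,(G*\rho')(z),$$
by an integration by parts. The second identity follows by expanding the product. Finally,
\begin{equation}\label{AB}
T_{G_1}[\rho-q](z)=\tfrac12ab,\qquad a:=\int_{-\infty}^ze^{x-z}(\rho-q)\,dx,\quad b:=\int_z^\infty e^{z-y}(\rho-q)\,dy,
\end{equation}
and $v-q=\frac{a+b}2$, $v'=\frac{b-a}2$.
\end{proof}

Equation \eqref{EQ} is \eqref{EQh} with $h(t)=t-W'(t)$. By Lemma~\ref{FLUX}, if $u$ is a bounded solution and $\rho:=h(u)$, then
\begin{equation}\label{HAM}
\HH(u):=T_G[\rho-q](z)-\tfrac12(u(z)-q)^2+W(u(z))
\end{equation}
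depends neither on $z$ nor on $q$. It is unchanged by translations and reflections of $u$. Conserved quantities for \eqref{EQ} were found in \cite{CSM,CS1}; integral expressions of the type \eqref{HAM} appear in \cite{BS}.

\section{Wells cannot be crossed: proof of Theorem~\ref{WELL}}\label{S:WELL}

Let $a:=1-2s$ and let $\bar u$ be the extension of $u$ from \cite{CaS}. Then ${\rm div}(y^a\nabla\bar u)=0$ for $y>0$, and $k\,y^a\bar u_y\to W'(u)$ as $y\to0$, for a constant $k>0$. The $x$-derivatives of $\bar u$ are bounded, $|\nabla\bar u|\le C/y$, and integrating the equation in $y$ gives
\begin{equation}\label{UY}
k\,y^a\bar u_y=W'(u)+O(y^{1+a}).
\end{equation}
Hence the function
$$\Pi(x,y):=W(u(x))-\frac k2\int_0^yt^a\big(\bar u_x^2-\bar u_y^2\big)(x,t)\,dt$$
is bounded, and tends uniformly to $W(u)\ge0$ as $y\to0$. The equation gives $\Pi_x=ky^a\bar u_x\bar u_y$, and then
\begin{equation}\label{PI}
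|\nabla\Pi|=\frac k2\,y^a|\nabla\bar u|^2,\qquad\Delta\Pi=-\frac ay\,|\nabla\Pi|.
\end{equation}
Consequently, $\Pi-\psi$ cannot have a local minimum at a point where
\begin{equation}\label{SUB}
y\,\Delta\psi>|a|\,|\nabla\psi|.
\end{equation}

For $0<\gamma<1-|a|$ and $\eta>0$, the function $\psi=-\eta y^\gamma$ satisfies \eqref{SUB}. If $\inf\Pi<0$, then for small $\eta$ the infimum of $\Pi-\psi$ is negative, and it is approached with $y$ in a compact subset of $(0,\infty)$. After replacing $u$ by a limit of translates it is attained, which is impossible. So $\Pi\ge0$. Since $u$ is nonconstant, \eqref{PI} and the strong maximum principle give $\Pi>0$ for $y>0$.

Suppose now that $W(u(x_0))=0$, say with $x_0=0$. In the region $\{x^2<y<(1-|a|)/4\}$, the function $\psi=c\,(y-x^2)^2$ satisfies
$$\Delta\psi-|a|\,y^{-1}|\nabla\psi|\ge c\,\big(2(1-|a|)-4y\big)>0.$$
For small $c$ it lies below $\Pi$ on the boundary of this region. Therefore $\Pi(0,y)\ge cy^2$ for small $y$. On the other hand $W'(u(0))=0$, so \eqref{UY} gives $|\bar u_y(0,y)|\le Cy$, and $\Pi(0,y)\le Cy^{3+a}$. Since $3+a>2$, this is a contradiction. \qed

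\section{Orbits far from the separatrix}\label{S:FAR}

In this section and the next, $W$ satisfies \eqref{W}, solutions take values in $[0,1]$, and $\e=1-s$ is small. Constants do not depend on $s$ or on the solution. Rescaling $x$, we assume that $W''(0)=W''(1)=1$.

For a solution $u$ we set $\rho:=h(u)$, $v:=G_1*\rho$ and $r:=D*\rho$, so that
\begin{equation}\label{ODE}
u=v+r,\qquad -v''+v=h(v+r).
\end{equation}
Let $M:=\|u-u_*\|_\infty$. Since $h(u_*)=u_*$, we have $|\rho-u_*|\le CM$. Also $\int D=0$ and $\|D\|_{L^1}\le C\e$. Differentiating $u=v+D*h(u)$ twice and absorbing the small terms, we get
\begin{equation}\label{VR}
|v-u_*|+|v'|+|v''|\le CM,\qquad|r|+|r'|+|r''|\le C\e M.
\end{equation}
By Lemma~\ref{FLUX} and \eqref{HAM} with $q=u_*$,
\begin{equation}\label{HAM2}
\HH(u)=W(v)-\tfrac12v'^2+T+N(v,r),
\end{equation}
where $T:=T_D[\rho-u_*]$ and $N(v,r):=-\int_v^{v+r}(h(t)-u_*)\,dt$. In the range \eqref{VR},
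\begin{equation}\label{TN}
|T|+|N|\le C\e M^2,\qquad|\partial_vN|\le C\e M,\qquad|\partial_rN|\le CM.
\end{equation}

\begin{proposition}\label{FAR}
Let $\delta>0$. If $\e$ is small enough, every nonconstant solution with $\HH(u)\ge\delta$ is of type {\rm(ii)}, and it is determined by $\HH(u)$ up to translations.
\end{proposition}

\begin{proof}
Here the constants may depend on $\delta$. By \eqref{HAM2} we have $W(v)\ge\delta/2$, so $v$ stays in a fixed compact subinterval of $(0,1)$. On that interval, both $W(u_*)-W(v)$ and $-(v-u_*)W'(v)$ are comparable to $(v-u_*)^2$. Write $v-u_*=R\cos\alpha$ and $v'=-R\sin\alpha$. Then \eqref{HAM2} reads
\begin{equation}\label{EN}
E(\alpha,R):=\tfrac12R^2\sin^2\alpha+W(u_*)-W(u_*+R\cos\alpha)=W(u_*)-\HH(u)+T+N,
\end{equation}
with $E\asymp R^2$ and $\partial_RE\ge cR$. By \eqref{VR}, $\sup R\asymp M$. So \eqref{TN} and \eqref{EN} give $W(u_*)-\HH(u)\asymp M^2$, and then $R\asymp M$ everywhere. In particular, $\alpha$ can be chosen smooth. By \eqref{ODE},
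$$\alpha'=\Omega(\alpha,R,r):=\sin^2\alpha+\frac{h(v+r)-v}{R}\cos\alpha.$$
Since $h(v+r)-v=-W'(v)+O(\e M)$, we have
\begin{equation}\label{OM}
\Omega\asymp1,\qquad|\partial_R\Omega|+|\partial_r\Omega|\le C/M.
\end{equation}

Let $\tilde u$ be another nonconstant solution with the same $\HH$, and mark its quantities with a tilde. Then $\tilde M\asymp M$. Define $\phi$ by $\tilde\alpha\circ\phi=\alpha$, and write $\hat R:=\tilde R\circ\phi$, and similarly for the other quantities. Thus $\phi'=\Omega(\alpha,R,r)/\Omega(\alpha,\hat R,\hat r)\asymp1$. Set
$$\theta:=\|\phi'-1\|_\infty+M^{-1}\|R-\hat R\|_\infty+M^{-1}\|r-\hat r\|_\infty<\infty.$$
Then $|\rho-\hat\rho|\le C\theta M$. We change variables by $\phi$ in the integrals $\tilde r=D*(\tilde\rho-u_*)$ and $\tilde T$. By Lemma~\ref{D} and \eqref{BEND},
$$|r-\hat r|\le C\e\theta M,\qquad|T-\hat T|\le C\e\theta M^2.$$
Subtracting the two identities \eqref{EN} and using \eqref{TN}, we find $|R-\hat R|\le C\e\theta M$. Then \eqref{OM} gives $|\phi'-1|\le C\e\theta$. Altogether $\theta\le C\e\theta$, so $\theta=0$. Hence $\phi$ is a translation and $u=\tilde u\circ\phi$.

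Let $Z:=\{v'=0\}=\alpha^{-1}(\pi\Z)$ and $z\in Z$. We apply the above to $\tilde u=u(2z-\cdot)$, choosing $\tilde\alpha(z)=\alpha(z)$. Then $\phi$ is the identity, so $u$ is even about every point of $Z$, and therefore periodic. Also $r'=0$ on $Z$. By \eqref{VR} and \eqref{OM},
$$|r'|\le C\e M\,{\rm dist}(\cdot,Z),\qquad|v'|=R\,|\sin\alpha|\ge cM\,{\rm dist}(\cdot,Z).$$
So $u'$ vanishes only on $Z$.
\end{proof}

\section{Orbits near the separatrix and proof of Theorem~\ref{ORDER}}\label{S:NEAR}

We now consider nonconstant solutions with $\HH(u)\le\delta$. We write $o(1)$ for quantities which tend to $0$ as $\e+\delta\to0$, uniformly among these solutions, and we assume that $\e+\delta$ is small.

Let $\Theta$ be the increasing solution of $\Theta''=W'(\Theta)$ which joins $0$ to $1$, with $\Theta(0)=\frac12$. Consider any sequence of solutions with $\e+\delta\to0$. By \eqref{ODE}--\eqref{TN}, a subsequence converges in $C^1_{\rm loc}$ to a solution of $v''=W'(v)$ with values in $[0,1]$ and $W(v)\le\frac12v'^2$. This limit is $0$, $1$, or a translate of $\Theta(\pm\,\cdot)$.

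It follows that $u$ crosses the level $\frac12$ transversally, at points $\dots<x_k<x_{k+1}<\dots$, and that the gaps $d_k:=x_{k+1}-x_k$ satisfy $1/d_k=o(1)$. Let $\chi$ be the indicator function of $\{u>\frac12\}$, and let $\ell(x)$ be the distance from $x$ to the set of crossings. Then
\begin{equation}\label{SHAPE}
u=\Theta\big((2\chi-1)\ell\big)+o(1)\qquad\text{uniformly in }\R.
\end{equation}
Since $h(q)=q$ and $h'(q)=0$ for $q\in\{0,1\}$, the function $\eta:=\rho-\chi$ satisfies $|\eta|\le C|u-\chi|^2$. There is at least one crossing: otherwise $\|u-\chi\|_\infty\le o(1)\|u-\chi\|_\infty$, and $u$ would be constant.

For fixed $0<\beta<\beta'$ we introduce
$$w_\beta:=e^{-\beta\ell}+\e(1+\ell)^{-2s},\qquad K_{\beta'}(x):=e^{-\beta'|x|}+\e(1+|x|)^{-\sigma}.$$
These satisfy
\begin{equation}\label{CONV}
\int_\R K_{\beta'}(x-y)\big(w_\beta(y)+|\chi(y)-\chi(x)|\big)\,dy\le Cw_\beta(x).
\end{equation}
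Indeed, $\chi(y)=\chi(x)$ when $|x-y|<\ell(x)$. For the exponential part of the kernel, use $w_\beta(y)\le Ce^{\beta|x-y|}w_\beta(x)$. For the algebraic part, split the integral at $|x-y|=\ell(x)/2$.

Now $u-\chi=G*\eta+(G*\chi-\chi)$ and $G\le CK_1$. By \eqref{SHAPE}, $|\eta|$ is at most a small multiple of $|u-\chi|$ where $\ell$ exceeds a fixed constant. So \eqref{CONV} and Lemma~\ref{DECAY} yield
\begin{equation}\label{DEC}
|u-\chi|\le Cw_{0.95},\qquad|\eta|\le Cw^2,\qquad\text{where }w:=w_{0.7}.
\end{equation}

Next we compute $\HH(u)$ at the midpoint $z_k$ of a gap $(x_k,x_{k+1})$. Let $d$ be a lower bound for all the gaps, with $1/d=o(1)$, and set $\mu:=\e d^{-2s}$. Define
\begin{equation}\label{TAU}
\tau_k:=\frac1{\Gamma(2s)}\int_0^\infty t^{2s-1}e^{-td_k}A_k^-(t)\,A_k^+(t)\,dt,\qquad
A^\pm_k(t):=\sum_{j\ge0}(-1)^je^{-t(d_{k\pm1}+\dots+d_{k\pm j})}.
\end{equation}
The term with $j=0$ is $1$, and the sums stop if the crossings do.

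\begin{lemma}\label{EXPAND}
Let $q:=\chi(z_k)$, and let $a,b$ be as in \eqref{AB} with $z=z_k$. Then
\begin{equation}\label{SPLIT}
\HH(u)=\tfrac12ab+\frac g{2s}\,\tau_k+\mathcal R_k,\qquad|\mathcal R_k|\le o(1)\,(e^{-d_k}+\mu).
\end{equation}
Both $a$ and $b$ have the form $(\gamma_q+o(1))\,e^{-d_k/2}+O(\mu)$, with constants $\gamma_0,\gamma_1\ne0$.
\end{lemma}

\begin{proof}
Write $\rho-q=\chi_0+\eta$, where $\chi_0:=\chi-q$ has constant sign and vanishes on the gap. Using $(y-x)^{-\sigma-1}=\Gamma(\sigma+1)^{-1}\int_0^\infty t^\sigma e^{-t(y-x)}\,dt$, we find $T_{gx^{-\sigma}}[\chi_0](z_k)=\frac g{2s}\tau_k$. By \eqref{HAM}, the identity in \eqref{SPLIT} holds with
\begin{equation}\label{REM}
\mathcal R_k=T_{D-gx^{-\sigma}}[\chi_0]+\big(T_D[\chi_0+\eta]-T_D[\chi_0]\big)+\big(W(u)-\tfrac12(u-q)^2\big),
\end{equation}
evaluated at $z_k$.

By Lemma~\ref{D}, the first term is at most $C\e d^{-3}$ in absolute value. The second is a sum of double integrals, each containing a factor $\eta$. Note that $\int w^2\le C$ on every interval of length $d$. The pairs $(x,y)$ in which one variable carries a factor $\eta$, and the other is at distance at least $d/4$ from $z_k$, contribute at most
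$$C\e\int_\R w(y)^2\,(d+|y-z_k|)^{-\sigma}\,dy\le C\e d^{-\sigma}.$$
In the remaining pairs both variables lie within $d/4$ of $z_k$, and both carry $\eta$. They contribute at most $C\e\sup_{\{\ell\ge d/4\}}w^4\le C\e d^{-\sigma}$. The third term is bounded by $Cw(z_k)^3\le C(e^{-1.05\,d_k}+\mu^3)$. Since $\e d^{-\sigma}=\mu/d$, this proves \eqref{SPLIT}.

On $(x_k,z_k)$ we have $|\rho-q|\le Ce^{-1.4\ell}+C\e^2(1+\ell)^{-4s}$. So, for fixed $n$, the region $|x-x_k|>n$ contributes at most $Ce^{-0.4n}e^{-d_k/2}+C\mu$ to $a$. On $|x-x_k|\le n$ we use \eqref{SHAPE}. If $q=1$, this gives the expansion of $a$ with $\gamma_1=\int_\R e^x(h(\Theta)-1)\,dx$. Since $\Theta-1=G_1*(h(\Theta)-1)$, we have $\gamma_1=2\lim_{x\to+\infty}e^x(\Theta(x)-1)$. This is nonzero, as one sees by integrating $\Theta'=\sqrt{2W(\Theta)}$. The case $q=0$ and the expansion of $b$ are symmetric.
\end{proof}

\begin{lemma}\label{GAPS}
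Let $u,\tilde u$ have at least two crossings each, with $\HH(u)=\HH(\tilde u)$, and let $d$ be the infimum of all their gaps. Then their crossings are indexed by $\Z$, and all their gaps lie in $[d,\frac43d]$.
\end{lemma}

\begin{proof}
The sums in \eqref{TAU} are alternating, so $1-e^{-td}\le A_k^\pm\le1$. Hence
$$d_k^{-2s}-2(d_k+d)^{-2s}+(d_k+2d)^{-2s}\le\tau_k\le d_k^{-2s}.$$
Recall that $g\asymp\e$. Lemma~\ref{EXPAND}, applied to a gap of length at most $d+1$, gives
$$\HH(u)\ge ce^{-d}+\frac g{2s}\Big(\frac{11}{18}-o(1)\Big)d^{-2s}>0.$$
A gap longer than $\frac43d$ would give $\HH(u)\le o(1)e^{-d}+\frac g{2s}(\frac9{16}+o(1))d^{-2s}$. This is impossible, because $\frac9{16}<\frac{11}{18}$. Finally, on a half-line without crossings the solution would converge to $0$ or $1$, by \eqref{DEC}. Letting $z$ go to infinity in \eqref{HAM} would then give $\HH(u)=0$.
\end{proof}

Let $u,\tilde u$ be as in Lemma~\ref{GAPS}. Number the crossings so that $x_k$ and $\tilde x_k$ have the same orientation, and let $\phi$ be the piecewise affine map with $\phi(x_k)=\tilde x_k$. Set
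$$\theta:=d^{-1}\sup_k|d_k-\tilde d_k|.$$
Then $\frac34\le\phi'\le\frac43$, $|\phi'-1|\le\theta$, $\phi(z_k)=\tilde z_k$ and $\tilde\chi\circ\phi=\chi$. As before, $\hat u:=\tilde u\circ\phi$, and so on. Since $\frac34\cdot0.95>0.7$, estimate \eqref{DEC} gives $|\hat u-\chi|\le Cw$ and $|\hat\eta|\le Cw^2$.

\begin{lemma}\label{LIP}
We have $|\hat u-u|\le C\theta w$ and $|\hat\eta-\eta|\le C\theta w^2$.
\end{lemma}

\begin{proof}
The function $\psi:=\hat u-u$ vanishes at every $x_k$. It solves $\psi=G*(V\psi)+\mathcal E$, where $V:=\int_0^1h'(u+t\psi)\,dt$ and
$$\mathcal E(x):=\int_\R\big[G(\phi(x)-\phi(y))\,\phi'(y)-G(x-y)\big]\big(\hat\rho(y)-\chi(x)\big)\,dy.$$
We could subtract $\chi(x)$ because the bracket has integral zero. By \eqref{BEND} and $\phi'\ge\frac34$, the bracket is bounded by $C\theta K_{0.72}(x-y)$. So $|\mathcal E|\le C\theta w$, by \eqref{CONV}. Since also $|V|\le Cw$, we obtain
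\begin{equation}\label{PSI}
|\psi|\le C\,(\|\psi\|_\infty+\theta)\,w.
\end{equation}
As $\hat\eta-\eta=V\psi$, it remains to prove that $\|\psi\|_\infty\le C\theta$.

If this fails, there is a sequence along which $\e+\delta\to0$ and $\theta/\|\psi\|_\infty\to0$. In particular $\theta\to0$. By \eqref{PSI}, a point where $|\psi|\ge\frac12\|\psi\|_\infty$ is at bounded distance from a crossing. Translate that crossing to the origin, and reflect if necessary. Then $V\to h'(\Theta)$ locally uniformly.

Up to a uniformly small error, $\psi/\|\psi\|_\infty$ is the convolution of $G_1$ with a uniformly bounded function. Hence a subsequence converges locally uniformly to a bounded function $\psi_0\not\equiv0$ with $\psi_0''=W''(\Theta)\psi_0$ and $\psi_0(0)=0$. Bounded solutions of this equation have zero Wronskian with $\Theta'$, so they are multiples of $\Theta'$. Since $\Theta'(0)>0$, we have a contradiction.
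\end{proof}

\begin{proposition}\label{NEAR}
In the above setting, $\theta=0$. Thus $\phi$ is a translation and $u=\tilde u\circ\phi$.
\end{proposition}

\begin{proof}
Suppose that $\theta>0$. Exchanging $u$ and $\tilde u$ if necessary, we choose $k$ with $\tilde d_k-d_k\ge0.99\,\theta d$. We compare the three terms in \eqref{SPLIT}.

\smallskip\noindent\emph{The remainder.} Change variables by $\phi$ in the integrals of \eqref{REM} for $\tilde u$. The function $\chi_0$ is then the same for both solutions. By Lemmas~\ref{D} and~\ref{LIP} and the mean value theorem, as in \eqref{BEND}, each kernel and each factor $\eta$ changes by at most $C\theta$ times the majorant used for it in Lemma~\ref{EXPAND}. The last term in \eqref{REM} changes by at most $C\theta w(z_k)^3$. Therefore
\begin{equation}\label{C1}
|\mathcal R_k-\tilde{\mathcal R}_k|\le o(1)\,\theta\,(e^{-d_k}+\mu).
\end{equation}

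\smallskip\noindent\emph{The algebraic term.} Let $S_j:=d_{k+1}+\dots+d_{k+j}$ and $F_j:=e^{-tS_j}-e^{-tS_{j+1}}+\dots\ge0$. Then $|\partial A_k^+/\partial d_{k+j}|=tF_j$ and $F_j+F_{j+1}=e^{-tS_j}$. Hence
$$\sum_{j\ge1}\Big|\frac{\partial A^+_k}{\partial d_{k+j}}\Big|\le t\sum_{j\ {\rm odd}}e^{-jtd},$$
and the same holds for $A_k^-$. Move along the segment from $(d_j)$ to $(\tilde d_j)$, parametrized by $[0,1]$, and let $y\in[d,\frac43d]$ be the current value of the $k$th gap. Since $1-2e^{-td}\le A_k^-A_k^+$ and $A_k^\pm\le1$, the derivative of $-\tau_k$ along the segment is at least
\begin{align*}
&\frac{\theta d}{\Gamma(2s)}\int_0^\infty t^{2s}e^{-ty}\Big(0.99-2e^{-td}-2\sum_{j\ {\rm odd}}e^{-jtd}\Big)dt\\
&\qquad=\frac{2s\,\theta d}{y^\sigma}\bigg[0.99-4\Big(\frac y{y+d}\Big)^\sigma-2\sum_{j=3,5,\dots}\Big(\frac y{y+jd}\Big)^\sigma\bigg].
\end{align*}
The bracket is smallest at $y=\frac43d$. For this $y$ and $\sigma=3$, convexity bounds it below by
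$$0.99-\frac{256}{343}-\int_2^\infty\Big(\frac4{4+3j}\Big)^3dj=0.99-\frac{256}{343}-\frac8{75}>0.13.$$
So the bracket exceeds $0.1$ for small $\e$, and
\begin{equation}\label{C2}
\frac g{2s}\,(\tau_k-\tilde\tau_k)\ge c\,\theta\mu.
\end{equation}

\smallskip\noindent\emph{The exponential term.} We claim that
\begin{equation}\label{C3}
ab-\tilde a\tilde b\ge c\,\theta e^{-d_k}-o(1)\,\theta\mu.
\end{equation}
Let $m:=e^{-(\tilde d_k-d_k)/2}$. Lemma~\ref{EXPAND} gives
$$|a|+|b|\le C(e^{-d_k/2}+\mu),\qquad|\tilde a|+|\tilde b|\le C(me^{-d_k/2}+\mu),\qquad ab\ge ce^{-d_k}-C\mu^2.$$
Note that $d\mu=o(1)$. If $\theta>d^{-1/2}$, then $m=o(1)$ and $\mu^2=o(1)\theta\mu$, so \eqref{C3} follows at once.

Assume that $\theta\le d^{-1/2}$. With $\omega(x):=\phi(x)-\phi(x_k)-(x-x_k)$ we have
$$\tilde a-ma=\int_{-\infty}^{z_k}m\,e^{x-z_k}\big[e^{\omega}\phi'\,(\hat\rho-q)-(\rho-q)\big]\,dx.$$
For $x<x_k$, $|e^\omega-1|\le\theta|x-x_k|\,e^{|x-x_k|/4}$, so this region contributes at most $C\theta e^{-d_k/2}$. On $(x_k,z_k)$ we have $0\le\omega\le\theta\ell$ and $me^\omega\le1$. There, by Lemma~\ref{LIP}, the integrand is at most $C\theta e^{x-z_k}(1+\ell)w^2$ in absolute value. Thus $|\tilde a-ma|\le C\theta(e^{-d_k/2}+\mu)$, and likewise for $b$. It follows that
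$$ab-\tilde a\tilde b\ge(1-m^2)(ce^{-d_k}-C\mu^2)-C\theta(e^{-d_k}+\mu^2).$$
Since $c\,\theta\sqrt d\le c\min\{1,\theta d\}\le1-m^2\le\theta d$, we obtain \eqref{C3} in this case too.

\smallskip
Combining \eqref{C1}--\eqref{C3}, we get $0=\HH(u)-\HH(\tilde u)\ge(c-o(1))\,\theta\,(e^{-d_k}+\mu)$, which is absurd. So $\theta=0$, and Lemma~\ref{LIP} gives $\hat u=u$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ORDER}]
Fix $\delta$ so small that this section applies for all small $\e$. Then take $\e$ so small that Proposition~\ref{FAR} applies as well. It remains to treat $\HH(u)\le\delta$.

If $u$ has exactly one crossing, it has limits $0$ and $1$ by \eqref{DEC}, and we set $J:=\R$. Otherwise, Proposition~\ref{NEAR} gives the uniqueness statement. Applied to $\tilde u=u(2z_k-\cdot)$ with $\tilde x_k=x_k$, it shows that $u$ is even about every $z_k$, hence periodic. In this case we set $J:=(z_{-1},z_0)$.

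We prove that $u'\ne0$ in $J$, assuming that the crossing in $J$ is increasing. Fix $B>\max_{[0,1]}|W''|$. Then
$$u'=((-\Delta)^s+B)^{-1}\big[(B-W''(u))\,u'\big].$$
By \eqref{G} and scaling, the kernel of this resolvent is a positive superposition of the functions $e^{-t|x|}$, with integral $1/B$. On functions which are odd about the endpoints of $J$, convolution with $e^{-t|x|}$ acts as a multiple of the Dirichlet Green operator of $-\partial^2+t^2$ in $J$. So the resolvent acts in $J$ through a positive kernel of mass at most $1/B$.

By the $C^1_{\rm loc}$ closeness to $\Theta$, we have $u'>0$ at all points of $J$ where $W''(u)\le\frac12$. Hence $\sup_J(u')^-\le(1-\frac1{2B})\sup_J(u')^-$. Thus $u'\ge0$ in $J$, and then $u'>0$ by positivity of the kernel.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{ACPN}]
If $W\in\WW$, Theorem~\ref{WELL} confines a bounded nonconstant solution between two consecutive integers, and Theorem~\ref{ORDER} applies. This covers $\sin u$, after an affine change of $u$. For $u-u^3$, a limit of translates of $u$ attains the value $S=\sup u$, whence $S-S^3\ge0$. So $u\le1$, and similarly $u\ge-1$. Now apply Theorem~\ref{ORDER} to $(u+1)/2$, with $W(t)=t^2(1-t)^2$.
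\end{proof}

\section{Two ground states and proof of Theorem~\ref{TWO}}\label{S:TWO}

From now on $s\in(0,1)$ is arbitrary and fixed. Let $X$ be the space of even continuous functions vanishing at infinity, with the supremum norm.

\begin{definition}\label{PULSE}
Let $h\in C^1(\R)$ with $h(0)=h'(0)=0$. A pulse is a function $U\in X\setminus\{0\}$ with $U=G*h(U)$. It is nondegenerate if every bounded solution of $\psi=G*(h'(U)\psi)$ is a multiple of $U'$.
\end{definition}

If $V$ is continuous and vanishes at infinity, the operator $K_V\psi:=G*(V\psi)$ is compact from $L^\infty(\R)$ to $C_0(\R)$. So $1-K_{h'(U)}$ is invertible on $X$ when $U$ is nondegenerate.

\begin{lemma}\label{PERSIST}
Let $U$ be a nondegenerate pulse for $h$. If $\tilde h(0)=\tilde h'(0)=0$ and $\tilde h$ is $C^1$-close to $h$ on a neighborhood of $\overline{U(\R)}$, then $\tilde h$ has a nondegenerate pulse close to $U$ in $X$.
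\end{lemma}

\begin{proof}
The implicit function theorem in $X$ gives a pulse $\tilde U$. On $L^\infty(\R)$, the operator $1-K_{\tilde h'(\tilde U)}$ is close to a Fredholm operator with one-dimensional kernel. So its kernel has dimension at most one, and it contains $\tilde U'$.
\end{proof}

We use the following result of \cite{FL}; see also \cite[Proposition 3.1 and Theorem 3]{FLS}. For $p$ as in Theorem~\ref{TWO}, the equation $(-\Delta)^sQ+Q=Q^p$ has a positive even solution $Q\in H^{2s+1}\cap C^\infty$, decreasing on $(0,\infty)$. The operator $(-\Delta)^s+1-pQ^{p-1}$ on $L^2(\R)$ has exactly one negative eigenvalue, counted with multiplicity, and its kernel is spanned by $Q'$.

Let $K:=K_{pQ^{p-1}}$. By Lemma~\ref{DECAY} with $w=(1+|x|)^{-\sigma}$, bounded solutions of $\psi=K\psi$ lie in $L^2$. Hence $Q$ is a nondegenerate pulse for $t_+^p$. Its maximum $M:=Q(0)$ exceeds $1$, because $M=(G*Q^p)(0)<M^p$.

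The key point is that a small positive source, concentrated at the top of $Q$, raises the top. Fix a smooth even function $\varphi$, nonincreasing on $(0,\infty)$, equal to $1$ on $[-\frac12,\frac12]$ and supported in $[-1,1]$. For $\eta>0$ set
$$\varphi_\eta:=\varphi(\cdot/\eta),\qquad\gamma_\eta:=\|G*\varphi_\eta\|_\infty,\qquad v_\eta:=\gamma_\eta^{-1}\,G*\varphi_\eta,\qquad\psi_\eta:=(1-K)^{-1}v_\eta\in X.$$

\begin{lemma}\label{TOP}
For small $\eta$ we have $\gamma_\eta\ge c\eta$, and $\psi_\eta\ge c$ on $[-\eta,\eta]$.
\end{lemma}

\begin{proof}
The behavior of $G$ near $0$ gives $\gamma_\eta\asymp\eta G(\eta)$, and $v_\eta\ge c$ on $[-\eta,\eta]$. If $s\le\frac12$, then $0\le v_\eta\le1$ and $\|v_\eta\|_{L^1}\le C/G(\eta)\to0$. So $Kv_\eta\to0$ uniformly, and $\psi_\eta=v_\eta+o(1)$.

If $s>\frac12$, then $v_\eta\to G/G(0)$ in $X$. It suffices to show that $Y:=(1-K)^{-1}G$ satisfies $Y(0)>0$. Let $\mathcal Q$ be the bilinear form of $(-\Delta)^s+1-pQ^{p-1}$. By Lemma~\ref{DECAY}, $Y\in L^2$. Hence $Y\in H^s$, and $\mathcal Q(Y,f)=f(0)$ for all $f\in H^s$.

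Taking the absolute value strictly decreases the Gagliardo seminorm of a function which changes sign. Therefore the even function $f:=|Q'|$ satisfies
$$\mathcal Q(f,f)<\mathcal Q(Q',Q')=0,\qquad\mathcal Q(Y,f)=f(0)=0.$$
If $Y(0)=\mathcal Q(Y,Y)\le0$, then $\mathcal Q\le0$ on the two-dimensional space of even functions spanned by $Y$ and $f$. This is impossible, since there is one negative eigenvalue and no even kernel.
\end{proof}

\begin{lemma}\label{P}
There are arbitrarily small $\eta,\kappa>0$ and a smooth positive $P\in X$ such that
$$P=G*(P^p+\kappa\varphi_\eta),\qquad P(\eta)>M,\qquad P'<0\ \text{ on }(0,\infty),\qquad P''(0)<0.$$
\end{lemma}

\begin{proof}
By the inverse function theorem at $Q$, the equation $P-G*P_+^p=\eta^{3/2}v_\eta$ has a solution $P=Q+\eta^{3/2}(\psi_\eta+o(1))$ in $X$ as $\eta\to0$. It is positive, hence smooth, and $\kappa:=\eta^{3/2}/\gamma_\eta\le C\eta^{1/2}$. Since $Q(\eta)\ge M-C\eta^2$, Lemma~\ref{TOP} gives $P(\eta)>M$.

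For the monotonicity we use moving planes in integral form, as in \cite{CLO}. Let $\rho_0:=P^p+\kappa\varphi_\eta$. For $x>l>0$ set
$$f_l(x):=P(2l-x)-P(x)=\int_l^\infty\big[G(x-y)-G(x+y-2l)\big]\big[\rho_0(2l-y)-\rho_0(y)\big]\,dy.$$
The first bracket is positive. The contribution of $\varphi_\eta$ to the second is nonnegative and not identically zero. So $f_l\ge0$ implies $f_l>0$, and in general
$$\sup f_l^-\le\Big(\sup_x\int_{\{y>l,\ f_l(y)<0\}}G(x-y)\,pP(y)^{p-1}\,dy\Big)\sup f_l^-.$$
The factor in parentheses is less than $1$ for large $l$. It is also less than $1$ near any $l_0>0$ with $f_{l_0}>0$, because the domain of integration then has small measure in each bounded interval. Hence $\{l>0:f_l\ge0\}$ is nonempty, open and closed in $(0,\infty)$. Thus $P$ and $\rho_0$ are nonincreasing on $(0,\infty)$. Finally,
$$P'(x)=\int_0^\infty\big[G(x-y)-G(x+y)\big]\rho_0'(y)\,dy<0\qquad(x>0).$$
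Dividing by $x$ and using Fatou's lemma, we get $P''(0)<0$.
\end{proof}

The last formula also shows that $Q'<0$ on $(0,\infty)$ and $Q''(0)<0$. Since $\varphi_\eta$ is supported where $P>M$, the functions $P$ and $Q$ solve one autonomous equation. It remains to secure nondegeneracy, which we do by deforming the profile and letting the nonlinearity follow.

\begin{proof}[Proof of Theorem~\ref{TWO}]
Fix $P$ as in Lemma~\ref{P}, with $4\kappa<\min\{\kappa_0,M^p-M\}$. For $t\in[0,1]$ set
$$P_t:=(1-t)P+tQ,\qquad\rho_t:=(1-t)\rho_0+tQ^p,\qquad V_t:=\rho_t'/P_t'.$$
Then $P_t=G*\rho_t$, $V_0=pP^{p-1}+\kappa\varphi_\eta'/P'$ and $V_1=pQ^{p-1}$. The quotient $q:=Q'/P'$ extends to a positive, even, continuous function, and
$$V_t=V_0+\frac{tq}{1-t+tq}\,(V_1-V_0).$$
So $V_t>0$, and $t\mapsto V_t$ is continuous from $[0,1]$ to $X$.

For complex $t$ with $0<{\rm Re}\,t<1$, the fraction above is bounded by $|t|/{\rm Re}\,t$. Hence $K_{V_t}$ is a holomorphic family of compact operators on the complexification of $X$. Since $1-K_{V_t}$ is invertible for real $t$ close to $1$, the analytic Fredholm theorem shows that it is invertible outside a discrete subset of the strip. From now on $t\in(0,1)$ is small and outside this subset.

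Define $h_t$ on $(0,P_t(0)]$ by $h_t(P_t(x))=\rho_t(x)$, and let $h_t=0$ on $(-\infty,0]$. Then $h_t'(P_t)=V_t$, so $h_t$ is $C^1$, with $h_t'(0)=0$, and $P_t$ is a pulse for $h_t$.

We check that $P_t$ is nondegenerate. By the choice of $t$, every bounded solution of $\psi=K_{V_t}\psi$ is odd. On odd functions, convolution with $G$ acts on $(0,\infty)$ through the positive symmetric kernel $\mathcal G(x,y):=G(x-y)-G(x+y)$. Thus
$$|\psi|\le\mathcal G(V_t|\psi|),\qquad|P_t'|=\mathcal G(V_t|P_t'|).$$
Integrating the inequality against $V_t|P_t'|\in L^1$, we see that it is an equality. So $\psi$ does not change sign on $(0,\infty)$. We apply this to $\psi-jP_t'$, with the constant $j$ chosen so that $\int_0^\infty(\psi-jP_t')V_tP_t'=0$, and find $\psi=jP_t'$.

Fix $M'\in(M,P(\eta))$. As $t\to0$, uniformly in $x$,
$$h_t(P_t)-P_t^p\to\kappa\varphi_\eta,\qquad h_t'(P_t)-pP_t^{p-1}\to\kappa\varphi_\eta'/P'.$$
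For small $t$, the inequality $P_t(x)\le M'$ forces $|x|>\eta$. So $h_t(y)\to y_+^p$ in $C^1((-\infty,M'])$. By Lemma~\ref{PERSIST}, $h_t$ has a second nondegenerate pulse, close to $Q$, with maximum less than $M'<P_t(0)$.

Extend $h_t$ to a $C^1$ function with $|h_t(y)-y_+^p|\le3\kappa$, equal to $y^p$ for large $y$. Then approximate it in $C^1$ by a smooth $h\ge0$ which vanishes on some half-line $(-\infty,\nu]$ with $\nu>0$. Both pulses persist, by Lemma~\ref{PERSIST}, and they are positive because $h\ge0$.

On $[0,M']$, the function $h(y)-y$ is $C^1$-close to $y^p-y$ and vanishes at $0$. So it has exactly one positive zero there, which is simple. For $y\ge M'$ it is at least $M^p-M-4\kappa>0$.
\end{proof}

\section{Chains of particles in equilibrium}\label{S:CHAIN}

Fix masses $m_0,m_1>0$. Given $e\in\{0,1\}^\Z$ and a sequence of gaps $d\in\ell^\infty(\Z)$ with $\inf d_k>0$, define the tensions
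$$S_k(d):=\sum_{i\le k<j}\frac{m_{e_i}m_{e_j}}{(d_i+\dots+d_{j-1})^{\sigma+1}}.$$
There are $n$ terms with $j-i=n$, and $\sigma>1$. So $S$ is a $C^2$ map with values in $\ell^\infty$, and its derivatives are bounded in terms of $\inf d_k$ and the masses. It is also continuous for the product topology on sets where the gaps are bounded above and below.

We need a known fact of Wiener type \cite{J,Sj}. A short proof is in Appendix~\ref{A:W}.

\begin{lemma}\label{WIENER}
Let $|A_{kl}|\le C_0(1+|k-l|)^{-\sigma}$, and let $\langle Av,v\rangle\ge c_0\|v\|_2^2$ on $\ell^2(\Z)$. Then $A$ is invertible on $\ell^\infty(\Z)$, and $\|A^{-1}\|$ is bounded in terms of $c_0$, $C_0$ and $\sigma$.
\end{lemma}

\begin{proposition}\label{CHAIN}
There are $0<\underline d<\overline d$ and $C$ with the following property. For every $e$ there exists $d^e\in[\underline d,\overline d]^\Z$ with $S_k(d^e)=1$ for all $k$, such that $A:=-DS(d^e)$ has an inverse of norm at most $C$ on $\ell^\infty$. If $e$ is $N$-periodic, so is $d^e$.
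\end{proposition}

\begin{proof}
Let $\underline d:=\min\{m_0,m_1\}^{2/(\sigma+1)}$. Given $d$ with all entries at least $\underline d$, let $\Phi_k(d)$ be the unique value of the $k$th gap for which $S_k=1$, the other gaps being fixed. The term $(i,j)=(k,k+1)$ shows that $\Phi_k\ge\underline d$. The bound $S_k\le C\sum_nn\,(d_k+(n-1)\underline d)^{-\sigma-1}$ shows that $\Phi_k\le\overline d$ for a suitable $\overline d$.

The map $\Phi$ is continuous on $[\underline d,\overline d]^\Z$ for the product topology. It preserves $N$-periodic sequences if $e$ is $N$-periodic. The Schauder--Tychonoff theorem gives a fixed point $d^e$. Finally, $0\le A_{kl}\le C\sum_{n>|k-l|}n^{-\sigma-1}$, and
$$\langle Av,v\rangle=(\sigma+1)\sum_{i<j}m_{e_i}m_{e_j}\frac{(v_i+\dots+v_{j-1})^2}{(d^e_i+\dots+d^e_{j-1})^{\sigma+2}}\ge c\|v\|_2^2.$$
So Lemma~\ref{WIENER} applies.
\end{proof}

On bounded subsets of $\ell^\infty$, the operator $A$ is continuous for the product topology. Closed balls are compact for this topology, so $A^{-1}$ has the same property.

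\section{Symbolic dynamics and proof of Theorem~\ref{CHAOS}}\label{S:CHAOS}

Let $h$, $\nu$ and the two pulses $U_0,U_1$ be given by Theorem~\ref{TWO}. Choose $R$ such that $U_0,U_1\le\nu/2$ outside $I:=[-R,R]$. Functions on $I$ are extended by zero. For $n\in\{0,1\}$ set
$$m_n:=\int h(U_n)>0,\qquad Z_n:=h'(U_n)\,U_n'.$$
Then $Z_n$ is smooth and supported in $I$, and $\int Z_nU_n'=\int Z_n\,(G*Z_n)>0$.

\begin{lemma}\label{LIN}
The operator $\mathcal L_n(\psi,c):=\big(\psi-h'(U_n)\,(G*\psi)-cZ_n,\ \int\psi Z_n\big)$ is invertible on $L^\infty(I)\times\R$.
\end{lemma}

\begin{proof}
It is a compact perturbation of the identity. Suppose that $\mathcal L_n(\psi,c)=0$. Testing the first component against $U_n'=G*Z_n$ gives $c=0$. By nondegeneracy, $G*\psi$ is then a multiple of $U_n'$. So $\psi$ is a multiple of $Z_n$, and the second component gives $\psi=0$.
\end{proof}

The next result glues the pulses. It allows a perturbation $\beta$ of the nonlinearity which is small only in the supremum norm. We write $z_k:=(x_k+x_{k+1})/2$.

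\begin{proposition}\label{GLUE}
For every small $\delta>0$ there are $\Lambda,\kappa,\nu_0>0$ with the following property. Let $\beta$ be smooth with $|\beta|\le\kappa$, and let $e\in\{0,1\}^\Z$. Then there are points $x_i$, with $x_0=0$ and $10R\le x_{i+1}-x_i\le\Lambda$, and a solution $u\ge\nu_0$ of $(-\Delta)^su+u=h(u)+\beta(u)$, such that
\begin{equation}\label{CLOSE}
|u-U_{e_i}(\cdot-x_i)|\le2\delta\qquad\text{on }[z_{i-1},z_i],\text{ for all }i.
\end{equation}
If $e$ is periodic, $u$ can be taken periodic.
\end{proposition}

\begin{proof}
We choose, in this order and independently of $e$, a small $r_0$, a small $\delta$, a large $L$ and a small $\kappa$.

\smallskip\noindent\emph{The unknowns.} Let $\mathcal X$ be the set of all $\big(d,(\psi_i,c_i)_{i\in\Z},\zeta\big)$ with
$$\|d-d^e\|_{\infty}\le r_0,\qquad\|\psi_i\|_{L^\infty(I)}+|c_i|\le\delta,\qquad\|\zeta\|_{L^\infty(\R)}\le\kappa.$$
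It is convex, and it is compact and metrizable for the product of the weak-$*$ topologies. Given a point of $\mathcal X$, set $x_0:=0$ and $x_{i+1}-x_i:=Ld_i$. Let $\Xi$ be the piecewise affine map with $\Xi(i)=x_i$, and define
\begin{gather*}
\rho:=\sum_i\big(h(U_{e_i})+\psi_i\big)(\cdot-x_i)+\zeta\circ\Xi^{-1},\qquad u:=G*\rho,\\
F(z):=T_G[\rho](z)-\int_0^{u(z)}(h+\beta),\qquad\hat S_k:=\frac{L^{\sigma+1}}{\sigma g}\,F(z_k).
\end{gather*}
By \eqref{TAIL}, on $[z_{i-1},z_i]$ we have
\begin{equation}\label{LOCAL}
u=(U_{e_i}+G*\psi_i)(\cdot-x_i)+O(L^{-\sigma}+\kappa).
\end{equation}
This implies \eqref{CLOSE}. Taking $4\delta\le\nu$, we see that $h(u)=0$ outside the intervals $x_i+I$.

In $F(z_k)$, the last integral and the terms containing $\zeta$ are $O(\kappa)$. What remains is
$$-\sum_{i\le k<j}\iint_{I\times I}G'(x_j-x_i+y-x)\,\big(h(U_{e_i})+\psi_i\big)(x)\,\big(h(U_{e_j})+\psi_j\big)(y)\,dx\,dy.$$
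So \eqref{TAIL} gives, uniformly in $k$ and with $o(1)\to0$ as $L\to\infty$,
\begin{equation}\label{SHAT}
\hat S_k=S_k(d)+O(\delta)+o(1)+O(\kappa L^{\sigma+1}).
\end{equation}

\smallskip\noindent\emph{The fixed point.} We define a map on $\mathcal X$ by
\begin{align*}
d^{\,\rm new}&:=d+A^{-1}(\hat S-1),\qquad\zeta^{\rm new}:=\beta(u\circ\Xi),\\
(\psi_i,c_i)^{\rm new}&:=\mathcal L_{e_i}^{-1}\Big(h(u(x_i+\cdot))-h(U_{e_i})-h'(U_{e_i})\,(G*\psi_i),\ 0\Big).
\end{align*}
We have $S(d)=1-A(d-d^e)+O(r_0^2)$. Hence, by \eqref{LOCAL} and \eqref{SHAT},
\begin{align*}
\|d^{\,\rm new}-d^e\|_\infty&\le C\big(r_0^2+\delta+o(1)+\kappa L^{\sigma+1}\big)\le r_0,\\
\|\psi_i^{\rm new}\|_\infty+|c_i^{\rm new}|&\le C(\delta^2+L^{-\sigma}+\kappa)\le\delta.
\end{align*}
So $\mathcal X$ is mapped into itself.

Convergence in $\mathcal X$ implies weak-$*$ convergence of $\rho$, and hence locally uniform convergence of $u$. It also implies convergence of each $T_G[\rho](z_k)$, because $G'(y-x)$ is integrable on $\{x<0<y\}$. So the map is continuous, and it has a fixed point by the Schauder--Tychonoff theorem. If $e$ is $N$-periodic, we restrict the map to the closed convex set of $N$-periodic data, which is invariant. Then $u$ has period $x_N$.

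\smallskip\noindent\emph{The multipliers vanish.} At the fixed point,
$$\rho=h(u)+\beta(u)+\sum_ic_iZ_{e_i}(\cdot-x_i).$$
Thus $u$ and $\rho$ are smooth with bounded derivatives, and Lemma~\ref{FLUX} gives $F'=\sum_ic_iZ_{e_i}(\cdot-x_i)\,u'$. Since $\hat S\equiv1$,
$$0=F(z_i)-F(z_{i-1})=-c_i\int_IZ_{e_i}'\,u(x_i+\cdot)=c_i\Big(\int_IZ_{e_i}U_{e_i}'+O(\delta)\Big).$$
Hence every $c_i$ is zero, and $u$ solves the equation.

Finally, $h(u)\ge0$ has mass at least $\frac12\min\{m_0,m_1\}$ in each $x_i+I$, and the gaps are at most $\Lambda:=L(\overline d+r_0)$. So $G*h(u)\ge2\nu_0$, for some $\nu_0>0$ independent of $e$ and $\kappa$. Taking $\kappa\le\nu_0$, we get $u\ge\nu_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{CHAOS}]
Fix $\delta$ so small that the two intervals $[\max U_n-2\delta,\max U_n+2\delta]$ are disjoint and lie above $\nu$. Let $f(t):=h(t)-t$, with positive zero $t_*$. Let $\mathcal I\subset(0,\infty)$ be a compact interval containing $\nu_0$, $t_*$ and these two intervals.

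Suppose that $\hat f$ is smooth and $|\hat f-f|<\kappa$ on $\mathcal I$. Choose a smooth $\beta$ with $|\beta|\le\kappa$ which equals $\hat f-f$ on $\mathcal I$. The solutions from Proposition~\ref{GLUE} take values in $\mathcal I$, so they solve $(-\Delta)^su=\hat f(u)$. They follow the itinerary $e$ as required, with level $\nu$ and the two intervals above.

We now transplant these solutions into $(0,1)$. Let $W_0\in\WW$ have its maximum at $u_*\in(0,1)$. The substitution $u\mapsto u_*+\eta(u-t_*)$ turns $f$ into
$$f_\eta(t):=\eta\,f\Big(t_*+\frac{t-u_*}\eta\Big),$$
and $\mathcal I$ into an interval $\mathcal I_\eta\ni u_*$ of length $O(\eta)$. On a slightly larger interval, $f_\eta$ and $-W_0'$ are $O(\eta)$, and both have the sign of $t-u_*$, with a simple zero at $u_*$.

Let $\chi$ be a cutoff function supported in the larger interval and equal to $1$ on $\mathcal I_\eta$. Fix a nonzero function $b\in C_c^\infty((u_*,1))$ with $b\ge0$. Define $W$ on $[0,1]$ by
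$$W(0)=0,\qquad W'=(1-\chi)\,W_0'-\chi f_\eta+j\,b,$$
where the constant $j=O(\eta^2)$ is chosen so that $W(1)=0$. For small $\eta$, the periodic extension of $W$ belongs to $\WW$, and $\|W-W_0\|_{C^1}=O(\eta)$. Moreover $-W'=f_\eta$ on $\mathcal I_\eta$. So every potential within $C^1$ distance less than $\eta\kappa$ of $W$ has the stated property. The union of these balls, over all $W_0$ and small $\eta$, is open and dense in $\WW$.
\end{proof}

The oscillations were made small only to obtain density. One may equally map $\mathcal I$ onto any compact subinterval of $(0,1)$ and extend the potential to an element of $\WW$.

\begin{proof}[Proof of Corollary~\ref{ENTROPY}]
The set $\{u>\lambda\}$ splits into clusters of diameter at most $2R$, at mutual distance at least $8R$. There is one cluster for each $i$, and the maximum of $u$ on it reveals $e_i$. Hence $u$ determines $e$ up to a shift, and $u$ has no limit at either end. If $e$ is not periodic, neither is $u$. The periodic sequence generated by the word $001011$ is not a shift of its reversal, so the corresponding periodic solution is not even about any point.

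Let $\delta_0>0$ be smaller than the mutual distances of $\{\lambda\}$, $J_0$ and $J_1$. Suppose that two of our solutions differ by at most $\delta_0$ on $[-R,n\Lambda+3R]$. There, a maximum point in a cluster of either solution lies in a cluster of the other. This pairs the clusters in order, starting from those at $x_0=0$, and paired clusters carry the same symbol. So the itineraries agree for $0\le i<n$.

Thus there are $2^n$ solutions which are pairwise more than $\delta_0$ apart on an interval of length $n\Lambda+4R$. The solutions with values in $[0,1]$ form a compact set for locally uniform convergence, and the translation flow on it has entropy at least $\Lambda^{-1}\log2$.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{D}}\label{A:D}

For $x>0$ we have
$$D(x)=\frac1\pi\,{\rm Re}\int_0^\infty m(\xi)\,e^{ix\xi}\,d\xi,\qquad m(\xi):=\frac{\xi^2-\xi^{2s}}{(1+\xi^2)(1+\xi^{2s})}.$$
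We rotate the path of integration to the ray $\xi=te^{i\pi/4}$. On this ray $|e^{ix\xi}|=e^{-xt/\sqrt2}$, both $\xi^2$ and $\xi^{2s}$ have nonnegative real part, and
$$|\xi^2-\xi^{2s}|\le C\e\,(1+|\log t|)\max\{t^2,t^{2s}\}.$$
Since $s\ge\frac9{10}$, it follows that
$$|m(\xi)|\le C\e(1+t)^{-3/2},\qquad|m(\xi)-(\xi^2-\xi^{2s})|\le C\e t^3.$$
The first bound gives $x^j|D^{(j)}(x)|\le C\e$.

Along the ray, ${\rm Re}\int\xi^ke^{ix\xi}\,d\xi=-\Gamma(k+1)\sin(\pi k/2)\,x^{-k-1}$ for $k>0$. So the function $\xi^2-\xi^{2s}$ contributes exactly $gx^{-\sigma}$ to $D$. The second bound then gives the second estimate of the lemma. Since $g\le C\e$, the first estimate follows as well. \qed

\section{Proof of Lemma~\ref{WIENER}}\label{A:W}

We use the commutator argument of \cite{Sj}. Fix a large integer $N$. Let $\chi_n(k):=(1-|k-n|/N)_+$ and, for $v\in\ell^\infty$, let $\|v\|_*:=\sup_n\|\chi_nv\|_2\ge\|v\|_\infty$. The $\ell^2$ norm of $v$ on any $2N+1$ consecutive integers is at most an absolute constant times $\|v\|_*$. Now
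$$(A\chi_nv-\chi_nAv)_k=\sum_jA_{k,k+j}\,\big(\chi_n(k+j)-\chi_n(k)\big)\,v_{k+j}.$$
For fixed $j$, the middle factor is at most $\min\{1,|j|/N\}$ in absolute value, and it is supported in two such intervals. Hence
$$c_0\|\chi_nv\|_2\le\|A\chi_nv\|_2\le\sqrt{2N}\,\|Av\|_\infty+C\|v\|_*\sum_j\frac{\min\{1,|j|/N\}}{(1+|j|)^\sigma}.$$
The sum tends to $0$ as $N\to\infty$. Taking the supremum over $n$ and absorbing the last term, we get $\|v\|_\infty\le C\|Av\|_\infty$. The same bound holds for $(1-t)A+t$, uniformly in $t\in[0,1]$. The method of continuity then shows that $A$ is onto. \qed

\end{document}
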